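\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\K}{{\sf K}}
\newcommand{\kk}{{\sf k}}
\newcommand{\bW}{{\sf W}}
\newcommand{\calo}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Lotimes}{\overset{\rm L}{\otimes}}
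\newcommand{\eend}{\operatorname{{\mathcal E}{\it nd}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dlog}{dlog}

\title{McKay equivalence for symplectic resolutions\\ in every tame characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction.}

Let $\K$ be an arbitrary field, $\langle V,\omega\rangle$ a symplectic
vector space of dimension $2m$ over $\K$, and $\Gamma\subset Sp(V)$ a
finite subgroup, with quotient map $\eta:V\to Y=V/\Gamma$. By a {\em
crepant resolution} we mean a proper birational map $\pi:X\to Y$ from a
smooth variety on which the volume form of $V$ has neither zeros nor
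poles. Every resolution to which $\omega$ extends as a symplectic form
is crepant. We do not assume that $\pi$ is projective. Put
$$
\PP=(\pi^*\eta_*\calo_V)^{\vee\vee}.
$$
Our result is

\begin{theorem}\label{main}
Assume that $|\Gamma|$ is invertible in $\K$. Then for every crepant
resolution the sheaf $\PP$ is a vector bundle, and $\RHom(\PP,-)$ is an
$\calo(Y)$-linear equivalence
$$
D^b(\Coh(X))\cong D^b(\Coh^\Gamma(V)).
$$
The same holds if $\K$ is a Dedekind domain in which $|\Gamma|$ is
invertible, $V=\K^{2m}$, and $\pi$ is a proper map from a smooth
$\K$-scheme which is a crepant resolution over each point of $\Spec\K$.
\end{theorem}

The condition on the characteristic is also necessary. Indeed, if $\K$
has characteristic $p$ and $C\subset\Gamma$ has order $p$, then
$$
\Ext^i_{\Coh^\Gamma(V)}(\calo_V,\calo_0\otimes\K[\Gamma/C])
=H^i(C,\K)\neq0\qquad\text{for all }i\geq0,
$$
and this cannot happen on a smooth variety. Thus a symplectic resolution
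over a field satisfies the McKay equivalence {\em if and only if} the
characteristic does not divide $|\Gamma|$.

The equivalence was conjectured by M.~Reid \cite{R}. It was established
by R.~Bezrukavnikov and D.~Kaledin \cite{BK1} over algebraically closed
fields of characteristic $0$. Their argument assumes that $\pi$ is
projective, and it also covers the reductions of such a resolution modulo
sufficiently large primes, with no explicit bound. The vector bundles
which give the equivalence are now called Procesi bundles. I.~Losev
classified them for wreath products over $\mathbb C$ \cite{L1} and
extended the construction to $\mathbb Q$-factorial terminalizations
\cite{L2}. In small characteristic we know of two earlier cases. For
$\dim V=2$, the equivalence of \cite{KV} follows from \cite{AV}. For the
Hilbert scheme of $n$ points, the equivalence of \cite{H} and \cite{BKR}
is used in characteristic $p>n$ in \cite{G}. The formula for $\PP$ is
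known in both cases. We prove nothing here about Reid's conjecture for
non-symplectic groups.

We follow \cite{BK1} in quantizing $X$ in characteristic $p$. There is,
however, a real obstacle to running that proof for small $p$. The Weyl
algebra of $V$ has a simple module $\sigma$ of dimension $p^m$ on which
$\Gamma$ acts, and quantization produces only those summands of a Procesi
bundle which correspond to the constituents of $\sigma^*$. For large $p$
these are all the irreducible representations; this is the content of the
Morita equivalence of \cite[Lemma 6.1]{BK1}. But for
$\Gamma=\mu_l^m\rtimes S_m$ with $l>p$ we have $\dim\sigma<l^m$, so some
representations are missing, and the Morita equivalence is false.

Our remedy is to {\em iterate}. The incomplete bundle has no higher
self-extensions, so it can be quantized in its turn. This multiplies the
supply of representations by $\sigma^*$ once more, and after finitely many
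steps all of them appear. Each step needs its own quantization of $X$,
adapted to the bundle at hand. We find these quantizations by working
backwards from $\PP$ along the codimension $2$ strata of $Y$. We then
extend them to $X$ by the results of \cite{BK2}, which replace the Hodge
vanishing assumed in \cite{BK1} by a condition on $\calo_X$ alone. This
proves the Theorem in odd characteristic. Characteristic $2$ is treated
directly, and the other cases are deduced from these.

\subsection{Notations.}
We write $\Lambda=\calo(V)\#\Gamma$ and regard it also as a sheaf on $Y$.
It has finite global dimension, and finitely generated right
$\Lambda$-modules are the objects of $\Coh^\Gamma(V)$. The averaging
idempotent of $\Gamma$ is denoted by $e$. For $i=0,1$, let $V_i\subset V$
be the open set of points whose stabilizer $H$ has $\codim V^H\leq2i$.
Put $Y_i=V_i/\Gamma$ and $X_i=\pi^{-1}(Y_i)$, and let $j:X_1\to X$ be the
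embedding. The subspaces $V^H$ are symplectic, so
$\codim(V\setminus V_i)\geq2i+2$. By crepancy $X_0=Y_0$, and on this set
$\Lambda=\eend(\eta_*\calo_V)$.

In Sections~\ref{gen}--\ref{quant} we work over an algebraically closed
field $\kk$ in which $|\Gamma|$ is invertible. In characteristic $p$, a
prime denotes the Frobenius twist, and $F:Z\to Z'$ is the relative
Frobenius map. We identify $\calo_{Z'}$ with $\calo_Z^p$.

\section{Tilting bundles.}

We begin with a version of \cite[Proposition 2.2]{BK1}, and include the
proof to show that it does not need projectivity.

\begin{lemma}\label{tilt}
Let $\R$ be a vector bundle on $X$ with $\End(\R)=\Lambda$ and
$\Ext^i(\R,\R)=0$ for $i>0$. Then $\RHom(\R,-)$ is an equivalence from
$D^b(\Coh(X))$ to $D^b(\Coh^\Gamma(V))$, with inverse
$-\Lotimes_\Lambda\R$.
\end{lemma}

\begin{proof}
The second functor is fully faithful and left adjoint to the first. So
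every $\F$ fits into a triangle $\F_1\to\F\to\F_2$ with $\F_1$ in its
image and $\RHom(\R,\F_2)=0$. The canonical bundle of $X$ is trivial, so
Grothendieck duality for $\pi$ gives $\RHom(\F_2,\R)=0$, and the triangle
splits. The skyscraper sheaf of a closed point is indecomposable and is
not orthogonal to $\R$, so it lies in the image. Hence for any $\F$ the
object $\F_2$ is orthogonal to all skyscrapers, and $\F_2=0$.
\end{proof}

The algebra $\Lambda$ acts on $\PP$. The map $\Lambda\to\pi_*\eend(\PP)$
is an isomorphism over $Y_0$, its target is torsion-free, and
$\Lambda=H^0(Y_0,\Lambda)$. Therefore it is an isomorphism, and
Theorem~\ref{main} reduces to

\begin{theorem}\label{evb}
In the situation of Theorem~\ref{main}, the sheaf $\PP$ is locally free
and $\Ext^i(\PP,\PP)=0$ for $i>0$.
\end{theorem}

This statement can be checked after extending the base field.

\subsection{Formal extensions.}
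Recall that a vector bundle $\E$ lifts to any flat formal deformation of
the structure sheaf, commutative or not, if $\Ext^2(\E,\E)=0$. Any two
lifts are isomorphic if $\Ext^1(\E,\E)=0$. We will combine this with the
following

\begin{lemma}\label{hartogs}
Let $T$ be a regular excellent scheme, and let $T_0\subset T$ be a regular
divisor with equation $t=0$. Let $\F$ be a reflexive coherent sheaf on
$T$, and $\G$ a vector bundle on the completion of $T$ along $T_0$. If the
completion of $\F$ is isomorphic to $\G$ outside a closed subset
$D\subset T_0$ with $\codim_{T_0}D\geq2$, then it is isomorphic to $\G$
everywhere.
\end{lemma}

\begin{proof}
We may take $T=\Spec A$. Let $\widehat A$ be the $t$-adic completion. The
sections of each $\G/t^n\G$ extend uniquely across $D$. So the given
isomorphism defines a map of reflexive $\widehat A$-modules
$H^0(\F)\otimes_A\widehat A\to H^0(\G)$. The closed subset of
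$\Spec\widehat A$ on which it is not bijective meets $T_0$ inside $D$.
Every component of this subset meets $T_0$, since $t$ lies in the Jacobson
radical. By Krull's theorem these components have codimension at least
$2$, so the map is bijective.
\end{proof}

\section{Generalities on crepant resolutions.}\label{gen}

Let $H$ be the stabilizer of a point of $V_1\setminus V_0$. Then
$V=W\oplus V^H$ with $\dim W=2$. Let $S\to W/H$ be the minimal resolution.
Let $\widetilde U\subset V$ be the set of points whose stabilizer lies in
$H$, and put $U=\widetilde U/H\subset W/H\times V^H$. The map $U\to Y_1$
is \'etale, and $V\times_YU=\Gamma\times^H\widetilde U$. We call $U$ a
{\em chart}, and denote base change to $U$ by a subscript. The charts and
$Y_0$ cover $Y_1$.

The next statement is well known in characteristic $0$; part (i) is the
age computation of \cite{IR}. We need it in characteristic $p$.

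\begin{prop}\label{geom}
\begin{enumerate}
\item The inertia groups in $\Gamma$ of an exceptional prime divisor
$E\subset X$ are generated by elements $g$ with $\codim V^g=2$, and
$\pi(E)=\eta(V^g)$. In particular, $\codim(X\setminus X_1)\geq2$.
\item For every chart we have $X_U\cong(S\times V^H)_U$.
\item If $\kk$ has characteristic $p>0$, then $H^i(X,\calo_X)=0$ for
$i>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $v$ be a valuation of $\kk(V)$ lying over $E$, with value group
$\mathbb Z$. Its inertia group is cyclic, generated by an element $g$ of
order $r$. Since $\pi$ is crepant and the ramification is tame, the volume
form has order $r-1$ along $v$. The center of $v$ on $V$ lies in $V^g$.
Let $c\geq2$ be its codimension, and let $2l=\codim V^g$.

At a general point of the center choose local coordinates $x_i$ such that
$x_1,\dots,x_c$ define the center, $x_1,\dots,x_{2l}$ define $V^g$, and
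$x_ix_{i+l}$ is $g$-invariant for $i\leq l$. Then $v(x_ix_{i+l})$ is a
positive multiple of $r$. A wedge product of forms $\dlog x_i$ has at most
a simple pole along any divisor. Therefore
$$
r\geq\sum v(x_i)\geq lr+(c-2l).
$$
If $l=0$, then $r=1$ and $c\leq1$, which is false. So $l=1$ and $c=2$.

(ii) Over the generic point of $0\times V^H$, both varieties are the
minimal resolution. So they agree outside the preimage of a proper closed
subset of $0\times V^H$, and by (i) they have the same prime divisors.
Write $S$ as the blow-up of an ideal $J\subset\calo(W/H)$ cosupported at
the origin, with $J\calo_S=\calo_S(-D)$. Regard $D$ as a divisor on $X_U$.
The ideal sheaf $\J=J\cdot\calo_{X_U}(D)$ then contains a nonzero
polynomial $f\in\calo(V^H)$.

The Hasse derivatives along $V^H$ act on the function field and commute
with $J$. They preserve $\calo_{X_U}(D)$, since this is a condition in
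codimension $1$ and holds on $S\times V^H$. So they preserve $\J$. Some
derivative of $f$ is a nonzero constant, whence $\J=\calo$. We obtain a
morphism $X_U\to(S\times V^H)_U$. It is proper, birational and, by
crepancy, \'etale, hence an isomorphism.

(iii) Choose $a\in\calo(Y)$, $a\neq0$, which annihilates
$H^i(X,\calo_X)$. The ring $\calo(Y)$ is a direct summand of a polynomial
ring, so it is strongly $F$-regular \cite{HH}. Thus for some power $\Phi$
of the absolute Frobenius there is a map $\phi:\Phi_*\calo_Y\to\calo_Y$
with $\phi(a)=1$. On $Y_0$, the map $\phi$ is the iterated Cartier
operator attached to the volume form, precomposed with multiplication by a
regular function. Hence it extends to $X$. The identity of $\calo_X$ now
factors as
$$
\calo_X\longrightarrow\Phi_*\calo_X\overset{a}{\longrightarrow}
\Phi_*\calo_X\overset{\phi}{\longrightarrow}\calo_X,
$$
and the middle arrow is zero on $H^i$.
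\end{proof}

By (i) and (ii), the form $\omega$ extends to a symplectic form on $X$.
Since $V\setminus V_1$ has codimension at least $4$, we also have
\begin{equation}\label{depth}
H^i(Y_1,\Lambda)=H^i(Y_1,\calo_Y)=0\qquad\text{for }i=1,2.
\end{equation}

\section{Procesi algebras.}

\begin{defn}
A {\em Procesi algebra} on $X_1$ is an Azumaya algebra $\A$ with an
isomorphism of $\calo_{Y_1}$-algebras $\Lambda\cong\pi_*\A$, such that
$R^i\pi_*\A=0$ for $i>0$.
\end{defn}

We view $\A$ as a subsheaf of the generic fiber of $\Lambda$, so it makes
sense to say that two Procesi algebras are equal. The idempotent $e$ has
rank one. Hence $\A=\eend(\R)$ for the vector bundle $\R=\A e$, and
$e\R=\calo$. We write $\R=\bigoplus_\tau\tau\otimes\R_\tau$, where $\tau$
runs over the irreducible representations of $\Gamma$.

The definition applies in particular to the surfaces $S\to W/H$. On a
chart we have $\Lambda_U\cong\Mat_d(\calo_{\widetilde U}\#H)$ with
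$d=[\Gamma:H]$. We call $\A$ {\em standard} if on each chart it equals
$\Mat_d(\A_S\boxtimes\calo_{V^H})$ for some Procesi algebra $\A_S$ on $S$.

\begin{example}\label{taut}
Let $\dim V=2$. By \cite[\S1]{AV}, which is valid in every characteristic,
the quotient of $\pi^*\eta_*\calo_V$ by its torsion is a vector bundle
whose dual has no $H^1$. This bundle is $\PP$. It is globally generated,
so $\eend(\PP)$ is a quotient of a sum of copies of $\PP^\vee$ and has no
higher cohomology. Thus $\eend(\PP)$ is a Procesi algebra. By
Proposition~\ref{geom}~(ii), in any dimension $\eend(\PP)|_{X_1}$ is a
standard Procesi algebra, with $\R=\PP|_{X_1}$.
\end{example}

\begin{lemma}\label{finite}
If $\dim V=2$, there are only finitely many Procesi algebras on $X$. All
of them are invariant under dilations.
\end{lemma}

\begin{proof}
Let $\A=\eend(\R)$ be one of them, and let $\Psi=-\Lotimes_\Lambda\R$ be
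the equivalence of Lemma~\ref{tilt}. Let $M$ be a finite-dimensional
$\Lambda$-module supported at the origin. Then $\Psi(M)$ is a generically
exact complex of vector bundles in degrees $-2,-1,0$, so its cohomology
lies in degrees $-1$ and $0$. Fix an ample line bundle $L$ and put
$$
\theta(M)=\chi(\Psi(M)\otimes L)-\chi(\Psi(M)).
$$
This number is additive, so it depends only on the $\Gamma$-module
underlying $M$.

For $x\in\pi^{-1}(0)$, the module $M_x=\Hom(\R,\calo_x)$ is the regular
representation of $\Gamma$, and $\theta(M_x)=0$. Let
$0\neq M\subsetneq M_x$ be a submodule. The triangle
$\Psi(M)\to\calo_x\to\Psi(M_x/M)$ shows that $\Psi(M)$ is a sheaf mapping
onto $\calo_x$. If its support were finite, then $M\to M_x$ would be onto.
So its support has dimension one, and $\theta(M)>0$.

Now take any finite collection of Procesi algebras, and choose a general
point $x_E$ on each exceptional curve $E$. For each algebra and each $E$,
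record which $\Gamma$-modules underlie proper nonzero submodules of
$M_{x_E}$. The number of possible records is bounded in terms of $\Gamma$.
So it suffices to show that two bundles $\R$, $\widetilde\R$ with the same
record are equal.

Let $a$ be the least integer with $\R\subset\widetilde\R(aE)$ at the
generic point of $E$. We get a nonzero map
$\widetilde M_{x_E}\to M_{x_E}$. If it were not bijective, then $\theta$
would be positive on both its kernel and its image, although these add up
to the regular representation. Hence $\R=\widetilde\R(aE)$ at the generic
point of $E$, and applying $e$ gives $a=0$. The two bundles agree in
codimension $1$, so they are equal.

Finally, the divisible group $\kk^*$ acts trivially on any finite set.
\end{proof}

\section{Quantizations.}\label{quant}

In this section $\kk$ has characteristic $p>2$. A {\em quantization} of a
smooth symplectic variety $Z$ is a sheaf $\calo_h$ of flat complete
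$\kk[[h]]$-algebras with $\calo_h/h=\calo_Z$, whose commutator is $h$
times the Poisson bracket modulo $h^2$. As in \cite{BK2}, a {\em
Frobenius-constant} quantization is equipped in addition with an
isomorphism $s$ from $\calo_{Z'}[[h]]$ onto its center, such that
$s(f^p)\equiv\widetilde f^{\,p}\bmod h^{p-1}$ whenever $\widetilde f$
lifts $f$.

\subsection{The Weyl algebra.}
Let $\bW=\kk[h]\langle V^*\rangle/(xy-yx=h\omega^{-1}(x,y))$, graded by
$\deg V^*=1$ and $\deg h=2$. It is free over its center $\calo(V')[h]$,
and it is an Azumaya algebra of degree $N=p^m$ where $h\neq0$. Its
completion is the basic example of a Frobenius-constant quantization. We
regard $\Lambda_h=\bW\#\Gamma$ as a sheaf on $Y'\times\Aff^1$.

The fiber of $\bW$ at $(0,1)\in V'\times\Aff^1$ is a matrix algebra
$\End(\sigma)$. The map $SL_N(\kk)\to PGL_N(\kk)$ is bijective, so
$\sigma$ is, in a unique way, a representation of $\Gamma$ with trivial
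determinant which induces the given action on $\End(\sigma)$. Since $V^*$
embeds into $\End(\sigma)$,
\begin{equation}\label{nonscalar}
\text{no element $\gamma\neq1$ of $\Gamma$ acts on $\sigma$ by a scalar.}
\end{equation}

\begin{lemma}\label{split}
Locally in the \'etale topology of $Y'\times\Gm$, there is a
$\Gamma$-equivariant isomorphism
$\bW\cong\End(\sigma)\otimes\calo_{V'\times\Gm}$ of Azumaya algebras. Any
two such isomorphisms differ locally by conjugation by a
$\Gamma$-invariant unit.
\end{lemma}

\begin{proof}
It suffices to work over the henselization $B$ of $V'\times\Gm$ at a
closed point $(v,c)$, equivariantly for the stabilizer $H$ of $v$. There
$\bW=\End(B^N)$. The obstruction to lifting the action of $H$ to $B^N$
lies in $H^2(H,B^*)$. It is killed by $|H|$ and, as one sees by taking
determinants, by $N$. So it vanishes. By the theorems of Maschke and
Nakayama, $\bW$ is then equivariantly isomorphic to the tensor product of
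$B$ with its fiber at $(v,c)$. A translation and a dilation, both
commuting with $H$, identify this fiber with $\End(\sigma)$.

An equivariant automorphism is conjugation by an element $g$ with
$\gamma(g)=u_\gamma g$, where $u_\gamma\in B^*$. The class of $u$ in
$H^1(H,B^*)$ is again killed by $|H|$ and $N$, so $g$ can be rescaled to
be invariant.
\end{proof}

Thus locally on $Y'\times\Gm$ we have an isomorphism
\begin{equation}\label{morita}
\Lambda_h\cong\End(\sigma)\otimes\Lambda'[h^{\pm1}],\qquad
\gamma\mapsto\sigma(\gamma)\otimes\gamma,
\end{equation}
which is well defined up to inner automorphisms. By an {\em order over
$\Lambda_h$} we mean a coherent sheaf of subalgebras of the generic fiber
of $\Lambda_h$ which contains $\Lambda_h$. Inner automorphisms of
$\Lambda_h$ preserve every such order. Moreover, an algebra containing
$\End(\sigma)$ is the tensor product of $\End(\sigma)$ with its
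centralizer. So \eqref{morita} gives a global bijection between orders
over $\Lambda_h$ and orders over $\Lambda'[h^{\pm1}]$ on $X_1'\times\Gm$.

\begin{defn}
Let $\C$ be a Procesi algebra on $X_1'$. Take the order over $\Lambda_h$
on $X_1'\times\Gm$ which corresponds to $\C[h^{\pm1}]$, and glue it to
$\Lambda_h$ on $X_0'\times\Aff^1$. We denote by $\Q(\C)$ the direct image
of the result on $X_1'\times\Aff^1$.
\end{defn}

The complement of the two open sets has codimension at least $2$, so
$\Q(\C)$ is a reflexive coherent sheaf of algebras.

\begin{prop}\label{back}
If $\C$ is a standard Procesi algebra on $X_1'$, then $\Q(\C)$ is locally
free, and $\Q(\C)/h=F_*\A$ for a standard Procesi algebra $\A$ on $X_1$.
\end{prop}

We call $\A$ the {\em predecessor} of $\C$.

\subsection{Dimension two.}
Assume that $\dim V=2$, so that $X_1=X$. We start from an arbitrary
Procesi algebra $\A=\eend(\R)$ on $X$, and construct a Procesi algebra
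$\C$ such that $\Q(\C)$ is locally free with $\Q(\C)/h=F_*\A$. This is
enough. Indeed, $\C$ determines $\A$, so the map $\A\mapsto\C$ is
injective (compare \cite[\S3]{L1}). The sets of Procesi algebras on $X$
and on $X'$ have the same cardinality, which is finite by
Lemma~\ref{finite}. So the map is also surjective.

\medskip\noindent{\em Step 1: a formal deformation of $\A$.}
Let $O\subset X$ be an affine open subset, and put $A=\A(O)$. By
Lemma~\ref{tilt}, the bundle $\R$ identifies the derived category of
quasi-coherent sheaves on $X$ with that of $\Lambda$-modules. Restriction
of scalars from $A$ to $\Lambda$ corresponds to the direct image from $O$,
so it is fully faithful on derived categories. This means that
$A\Lotimes_\Lambda A=A$. Consequently, for every $A$-bimodule $M$ the map
of Hochschild complexes $C^\bullet(A,M)\to C^\bullet(\Lambda,M)$ is a
quasi-isomorphism. It is bijective in degree $0$, so it remains a
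quasi-isomorphism when the terms of degree $0$ are removed.

For $M=A$, the cone of this map governs the deformations of $A$ equipped
with a homomorphism from a given deformation of $\Lambda$. Hence $A$ has a
flat formal deformation receiving a homomorphism from $\Lambda_h$, unique
up to a unique isomorphism. Taking $M=\A(O_1)$ for an affine
$O_1\subset O$, we see that the restriction maps lift uniquely. We obtain
a sheaf $\A_h$ deforming $\A$. On $X_0$ it is the completion of
$\Lambda_h$. It is locally a matrix algebra over the quantization
$\calo_h=e\A_he$ of $X$. Let $\Z$ be their common center. On $X_0$ we have
the isomorphism $s:\calo_{X_0'}[[h]]\to\Z$.

\medskip\noindent{\em Step 2: $\Z$ is a flat deformation of $\calo_{X'}$.}
The sheaf $\Z/h$ embeds into the Poisson center $\calo_X^p$, and we must
show that it is all of $\calo_X^p$. Let $f\in\calo(O)$ and
$O_0=O\cap X_0$. We construct functions $u_0=f,u_1,u_2,\dots$ on $O_0$
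such that the central element $\sum h^is(u_i^p)$ lies in $\calo_h(O)$.
Suppose that
$$
\sum_{i<n}h^is(u_i^p)=g+h^nw,\qquad g\in\calo_h(O),\quad w\in\calo_h(O_0).
$$
Then $h^n[w,-]=-[g,-]$ preserves $\calo_h(O)$. So does $h^{-1}[w,-]$,
because $\calo_h(O_0)/\calo_h(O)$ has no $h$-torsion. Thus the
differential of $w_0=w\bmod h$ is regular on $O$. By the Cartier
isomorphism, $\Omega^1_X/d\calo_X$ is locally free over $\calo_X^p$, so
$dw_0$ is exact on $O$. Hence $w_0+u_n^p\in\calo(O)$ for some
$u_n\in\calo(O_0)$, and the induction continues.

\medskip\noindent{\em Step 3: this deformation is trivial.}
Put $B=\calo(Y')[[h]]$. Since $H^2(X',\calo)=0$, an ample line bundle
lifts to the formal scheme $(X',\Z)$, which is therefore the completion of
a projective $B$-scheme $T$. Let $T^c=X'\times_{Y'}\Spec B$. Both schemes
are regular and birational to $\Spec B$. Both have trivial relative
dualizing sheaf, since this holds modulo $h$ and $H^1(X',\calo)=0$. So
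over the two-dimensional ring $B[h^{-1}]$ both are the minimal resolution.
Thus $T$ and $T^c$ are isomorphic outside the exceptional curves of their
special fibers, and these have codimension $2$.

Take an ample line bundle on $T$. The corresponding line bundle on $T^c$
has positive degree on $E\otimes\kk((h))$ for each exceptional curve
$E\subset X'$. So it has positive degree on $E$, and is ample as well. As
in \cite{MM}, the schemes $T$ and $T^c$ are now $\Proj$ of the same graded
$B$-algebra. Hence $s$ extends to an isomorphism
$\calo_{X'}[[h]]\cong\Z$.

\medskip\noindent{\em Step 4: passage to $h\neq0$.}
The sheaf $\A_h$ is now locally free over $\calo_{X'}[[h]]$. It is graded,
by Lemma~\ref{finite} and the uniqueness in Step 1. Since $\calo(Y')[h]$
is positively graded, $\A_h$ is the completion of a $\Gm$-equivariant
locally free sheaf of algebras $\Q$ on $X'\times\Aff^1$; see
\cite[Lemma 3.4]{BK1} and its proof. By the graded Nakayama lemma,
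$R\pi_*\Q=\Lambda_h$.

The bundle $\Q/h=F_*\A$ is self-dual, because $X$ has trivial canonical
bundle. So $(\det\Q)^{\otimes2}$ is trivial, and the determinant of
$\Q\otimes\Q^{op}\to\eend(\Q)$ is a function on $Y'\times\Aff^1$. By
\eqref{morita} it has no zeros on $Y_0'\times\Gm$, hence none on
$Y'\times\Gm$. Thus $\Q$ is an Azumaya algebra where $h\neq0$.

Under \eqref{morita}, the algebra $\Q$ therefore corresponds to a family
of Procesi algebras on $X'$ parametrized by $\Gm$. By Lemma~\ref{finite},
infinitely many members of the family are equal to one algebra $\C$. Then
the family agrees with $\C[h^{\pm1}]$ at the generic point of each divisor
$E\times\Gm$, and hence everywhere. So $\Q=\Q(\C)$, and
Proposition~\ref{back} is proved in dimension $2$.

\subsection{The general case.}

\begin{proof}[Proof of Proposition~\ref{back}]
The assertion can be checked on the charts. On a chart,
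$\C=\Mat_d(\C_S\boxtimes\calo)$ and
$\bW(V)=\bW(W)\otimes_{\kk[h]}\bW(V^H)$. By our normalization of the
determinant, $\sigma|_H$ is the tensor product of the corresponding
representation for $W$ with a trivial representation. Hence in
Lemma~\ref{split} we may use the isomorphism induced from the tensor
product of the isomorphisms for $W$ and $V^H$. This gives
$$
\Q(\C)=\Mat_d\bigl(\Q(\C_S)\boxtimes_{\kk[h]}\bW(V^H)\bigr)
$$
outside codimension $2$, and so everywhere by reflexivity. It remains to
apply the two-dimensional case to $\C_S$.
\end{proof}

To pass from $X_1$ to $X$ we use the classification of \cite{BK2}, in the
form stated in the introduction to \cite{BV}.

\begin{theorem}[Bezrukavnikov--Kaledin]\label{fedosov}
Let $\langle Z,\omega\rangle$ be a smooth symplectic variety over $\kk$.
A Frobenius-constant quantization of $Z$ determines a section $\alpha$ of
$\Omega^1_Z/d\calo_Z$ with $d\alpha=\omega$, and a class
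$\rho\in H^1_{et}(Z',\calo^*/\calo^{*p})$. Both are compatible with
restriction to open subsets. Fix any section $\alpha$ with
$d\alpha=\omega$. On the isomorphism classes of Frobenius-constant
quantizations with this $\alpha$, the invariant $\rho$ is injective if
$H^1(Z,\calo_Z/\calo_Z^p)=0$, and surjective if
$H^2(Z,\calo_Z/\calo_Z^p)=0$.
\end{theorem}

\begin{prop}\label{extend}
Every Frobenius-constant quantization of $X_1$ is the restriction of a
Frobenius-constant quantization of $X$.
\end{prop}

\begin{proof}
We have $\codim(X\setminus X_1)\geq2$. The section $\alpha$ extends to
$X$, since $\Omega^1_X/d\calo_X$ is locally free over $\calo_X^p$.
Restriction from $X'$ to $X_1'$ is bijective on $H^1_{et}(-,\calo^*)$, and
also on $H^2_{et}(-,\calo^*)$ by purity for the Brauer group \cite{C}. By
the five lemma, $\rho$ extends too.

Proposition~\ref{geom}~(iii) gives $H^2(X,\calo/\calo^p)=0$, so $X$ has a
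quantization with the extended invariants. Together with \eqref{depth} it
also gives $H^1(X_1,\calo/\calo^p)=0$, so this quantization restricts to
the given one.
\end{proof}

\section{Equivalences.}

We now prove Theorem~\ref{evb}. In the first three subsections the base is
an algebraically closed field $\kk$.

\subsection{Odd characteristic.}
Let $\A=\eend(\R)$ be a Procesi algebra on $X_1$, and let $I$ be a
nonempty set of irreducible representations of $\Gamma$. We say that $I$
is {\em good} for $\A$ if $j_*\bigoplus_{\tau\in I}\R_\tau$ is a vector
bundle on $X$ without higher self-extensions. By
Proposition~\ref{geom}~(iii), the set consisting of the trivial
representation is always good.

\begin{prop}\label{step}
Let $\C$ be a standard Procesi algebra on $X_1'$ with predecessor $\A$.
If $I$ is good for $\A$, then the set
$$
I^+=\{\tau\mid\sigma\otimes\tau\text{ has a constituent in }I\}
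$$
is good for $\C$.
\end{prop}

\begin{proof}
Let $e_I\in\kk[\Gamma]$ be the central idempotent attached to $I$. Put
$\Q=\Q(\C)$, $\B=e_I\Q e_I$ and $\E=j_*(e_I\A e)$. By assumption, $\E$ is
a vector bundle without higher self-extensions.

The completion of $e\Q e$ is a quantization of $X_1$ with center
$\calo_{X_1'}[[h]]$. Over $X_0$ it is \'etale locally the completed Weyl
algebra, so the congruence $s(f^p)\equiv\widetilde f^{\,p}\bmod h^{p-1}$
holds there. It then holds on $X_1$, because $\Q$ is locally free. By
Proposition~\ref{extend}, this quantization extends to a
Frobenius-constant quantization $\calo_h$ of $X$.

Lift $\E$ to a locally free right $\calo_h$-module $\E_h$. On $X_1$, the
completion of $e_I\Q e$ is another lift of $\E$. The two are isomorphic,
since by \eqref{depth}
$$
H^1(X_1,\eend(\E))=H^1(Y_1,e_I\Lambda e_I)=0.
$$
Thus $\eend_{\calo_h}(\E_h)$ is a locally free $\calo_{X'}[[h]]$-module
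which extends the completion of $\B$. Let $\overline\B$ be the reflexive
extension of $\B$ to $X'\times\Aff^1$. By Lemma~\ref{hartogs}, it is
locally free along $X'\times0$, and $\overline\B/h\cong F_*\eend(\E)$. The
latter sheaf has no higher cohomology, and $\pi$ is proper. So there is an
open neighborhood of $Y'\times0$ in $Y'\times\Aff^1$ over which
$\overline\B$ is locally free and $R^i\pi_*\overline\B=0$ for $i>0$.

Let $y\in Y'$ be a closed point, and choose $c\neq0$ so that $(y,c)$ lies
in this neighborhood. By \eqref{morita}, over an \'etale neighborhood of
$(y,c)$ the sheaf $\overline\B$ is isomorphic to the pullback of
$\eend(j_*\F)$, where
$$
\F=e_I(\sigma\otimes\C e)=\bigoplus_\tau
e_I(\sigma\otimes\tau)\otimes(\C e)_\tau.
$$
By flat descent, and since $y$ is arbitrary, $\eend(j_*\F)$ is locally
free on $X'$ and has no higher cohomology. A reflexive module over a
regular local ring is free if its endomorphism ring is a free module
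\cite[Theorem 4.4]{AG}. So $j_*\F$ is a vector bundle. Finally,
$(\C e)_\tau$ occurs in the sum above exactly when $\tau\in I^+$.
\end{proof}

Since $\kk$ is perfect, the twists $X^{(-r)}\to V^{(-r)}/\Gamma$ are
defined for all $r\geq0$, and are crepant resolutions. Let $\sigma_r$ be
the representation $\sigma$ for $V^{(-r)}$. Start with
$\A_0=\eend(\PP)|_{X_1}$, and let $\A_r$ be the predecessor of $\A_{r-1}$.
This is a standard Procesi algebra on $X_1^{(-r)}$. The trivial
representation is good for $\A_r$. Applying Proposition~\ref{step} $r$
times, we see that the set
$$
I_r=\{\tau\mid(\sigma_r\otimes\dots\otimes\sigma_1\otimes\tau)^\Gamma
\neq0\}
$$
is good for $\A_0$.

Let $\chi_i$ be the Brauer character of $\sigma_i$. For $\gamma\neq1$, the
number $\chi_i(\gamma)$ is a sum of $N$ roots of unity of order dividing
$|\Gamma|$, and by \eqref{nonscalar} they are not all equal. So
$|\chi_i(\gamma)|\leq qN$ for some $q<1$ independent of $i$. Therefore
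$$
\dim(\sigma_r\otimes\dots\otimes\sigma_1\otimes\tau)^\Gamma
\geq N^r\dim\tau\left(\frac1{|\Gamma|}-q^r\right).
$$
For large $r$ the right-hand side is positive, and $I_r$ contains every
irreducible representation. Since $\PP=j_*(\A_0e)$, this proves
Theorem~\ref{evb} for odd $p$.

\subsection{Characteristic two.}
Here $|\Gamma|$ is odd, and we show that $X$ is a product of surfaces.

The nontrivial irreducible representations of a group of odd order have
odd dimension and are not self-dual. So $V\cong M\oplus M^*$ for some
representation $M$, and the elements with $\codim V^g=2$ act on $M$ as
pseudo-reflections. Any two of them generate a group with a faithful
representation of dimension at most $2$, so they commute. Thus the normal
subgroup $\Delta\subset\Gamma$ generated by all such elements has the form
$\prod\mu_{l_i}$,where $l_i\geq1$ is odd and $\mu_{l_i}$ acts with weights $\pm1$ on its
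own pair of coordinates $x_i,y_i$. Let $S_i$ be the minimal resolution of
$\Aff^2/\mu_{l_i}$.

Let $\widetilde X$ be the normalization of $X$ in $\kk(V)^\Delta$. By
Proposition~\ref{geom}~(i) and the purity of the branch locus,
$\widetilde X\to X$ is \'etale. So $\widetilde X$ is a crepant resolution
of $V/\Delta$ on which $\Gamma/\Delta$ acts freely. Apply
Proposition~\ref{geom} to $\Delta$. It shows that $\widetilde X$ and
$\prod S_i$ have the same prime divisors, and agree over the set where at
most one of the functions $x_iy_i$ vanishes.

Let $\partial\subset\widetilde X$ be the sum of the toric prime divisors.
The form $\bigwedge_i(\dlog x_i\wedge\dlog y_i)$ has divisor $-\partial$,
and has at most simple poles on every blow-up. So a subvariety of
codimension $2$ lies in at most two components of $\partial$. Consider
$f=x_i^a/y_i^{l_i-a}$ with $0<a<l_i$. Suppose that its divisors of zeros
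and poles meet, and let $D$ be a component of their intersection. Then $D$
lies in two components of $\partial$ coming from $S_i$, and hence in no
others. So $x_ky_k$ does not vanish identically on $D$ for $k\neq i$, and
$\widetilde X$ agrees with $\prod S_i$ at the generic point of $D$. This
is impossible, since $f$ is a morphism from $S_i$ to $\mathbb P^1$.

Thus all the functions $f$ are morphisms $\widetilde X\to\mathbb P^1$. The
surface $S_i$ is the closure of their joint graph, so we get a morphism
$\widetilde X\to\prod S_i$. By crepancy it is an isomorphism. For $l_i>1$,
the exceptional chain of $S_i$ has even length, and so has a central node.
These nodes and the origin of $V^\Delta$ define a point of $\prod S_i$
fixed by $\Gamma/\Delta$. Hence $\Gamma=\Delta$ and $X=\prod S_i$. The
sheaf $\PP$ is the exterior product of the bundles of Example~\ref{taut},
and Theorem~\ref{evb} follows from the K\"unneth formula.

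\subsection{Characteristic zero.}
Define all the data over a finitely generated subring of $\kk$. After
localizing this ring, we may assume that $|\Gamma|$ is invertible, that
the fibers are crepant resolutions, and, by generic flatness, that $\PP$
is flat over the ring and its formation commutes with passage to the
fibers. The fibers over closed points have positive characteristic, so
Theorem~\ref{evb} holds for them. By flatness and Nakayama's lemma, $\PP$
is locally free at all closed points, and the sheaves
$R^i\pi_*\eend(\PP)$ with $i>0$ vanish at all closed points. So the same
holds everywhere. This completes the proof over a field.

\subsection{Dedekind rings.}
By flat descent, we may assume that $\K$ is a complete discrete valuation
ring with uniformizer $t$ and algebraically closed residue field $\kk$.
The Theorem is known on both fibers. The sets $X_1$ and the charts are
defined over $\K$ as before.

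For a chart, let $S$ be the connected component of the $H$-fixed locus in
the Hilbert scheme of $|H|$ points on $W$ which contains the free orbits.
It is smooth over $\K$, since $|H|$ is invertible, and it is projective
and birational over $W/H$. So its fibers are resolutions of the fibers of
$W/H$. By Example~\ref{taut} the minimal resolutions map to them, so they
are minimal. The tautological bundle $\R$ on $S$ is the pullback of
$\eta_*\calo_W$ modulo torsion, both over $\K$ and on each fiber. On each
geometric fiber, the line bundles $\det\R_\tau$ with $\tau\neq1$ form the
basis dual to the exceptional curves \cite{AV}.

We claim that $X_U\cong(S\times V^H)_U$. These two regular schemes agree
on the generic fiber and over $Y_0$, hence outside codimension $2$. Pass
to the completed local ring of $U$ at the generic point of
$0\times V^H_\kk$. There the closed fiber of $X_U$ has dimension one, so
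$X_U$ carries an ample line bundle. The corresponding bundle on
$S\times V^H$ is numerically equivalent to
$\bigotimes(\det\R_\tau)^{a_\tau}$ for some integers $a_\tau$. They are
all positive, as we see on the generic fiber. So this bundle is ample too,
and the two schemes agree over this local ring as in Step 3 above.

Now repeat the proof of Proposition~\ref{geom}~(ii). The ideal $\J$ is
cosupported on the special fiber, and contains a polynomial on $V^H$ which
is nonzero modulo $t$. One of its Hasse derivatives is a nonzero constant
modulo $t$. So $\J=\calo$, which proves the claim.

It follows that $\PP|_{X_1}$ is a vector bundle, and that it restricts on
the special fiber to the sheaf $\PP_\kk$ defined for that fiber. Lift
$\PP_\kk$ to a vector bundle on the $t$-adic completion of $X$. By
\eqref{depth}, this lift is isomorphic over $X_1$ to the completion of
$\PP$. By Lemma~\ref{hartogs}, $\PP$ is locally free along the special
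fiber, and $\PP/t\cong\PP_\kk$. Hence the sheaves $R^i\pi_*\eend(\PP)$
with $i>0$ vanish along the special fiber, as well as on the generic one.
This proves Theorem~\ref{evb}, and with it Theorem~\ref{main}.\qed

\begin{thebibliography}{BKR}

\bibitem[AV]{AV} M. Artin and J.-L. Verdier, {\em Reflexive modules over
rational double points}, Math. Ann. {\bf 270} (1985), 79--82.

\bibitem[AG]{AG} M. Auslander and O. Goldman, {\em Maximal orders},
Trans. Amer. Math. Soc. {\bf 97} (1960), 1--24.

\bibitem[BK1]{BK1} R. Bezrukavnikov and D. Kaledin, {\em McKay
equivalence for symplectic resolutions of singularities},
arXiv:math/0401002.

\bibitem[BK2]{BK2} R. Bezrukavnikov and D. Kaledin, {\em Fedosov
quantization in positive characteristic}, J. Amer. Math. Soc. {\bf 21}
(2008), 409--438.

\bibitem[BV]{BV} E. Bogdanova and V. Vologodsky, {\em On the
Bezrukavnikov--Kaledin quantization of symplectic varieties in
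characteristic $p$}, Compos. Math. {\bf 160} (2024).

\bibitem[BKR]{BKR} T. Bridgeland, A. King, and M. Reid, {\em The McKay
correspondence as an equivalence of derived categories}, J. Amer. Math.
Soc. {\bf 14} (2001), 535--554.

\bibitem[C]{C} K. \v{C}esnavi\v{c}ius, {\em Purity for the Brauer group},
Duke Math. J. {\bf 168} (2019), 1461--1486.

\bibitem[G]{G} M. Groechenig, {\em Hilbert schemes as moduli of Higgs
bundles and local systems}, Int. Math. Res. Not. (2014).

\bibitem[H]{H} M. Haiman, {\em Hilbert schemes, polygraphs and the
Macdonald positivity conjecture}, J. Amer. Math. Soc. {\bf 14} (2001),
941--1006.

\bibitem[HH]{HH} M. Hochster and C. Huneke, {\em Tight closure and strong
$F$-regularity}, M\'em. Soc. Math. France {\bf 38} (1989), 119--133.

\bibitem[IR]{IR} Y. Ito and M. Reid, {\em The McKay correspondence for
finite subgroups of $SL(3,\mathbb C)$}, in: Higher-dimensional complex
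varieties (Trento, 1994), de Gruyter, Berlin, 1996, 221--240.

\bibitem[KV]{KV} M. Kapranov and E. Vasserot, {\em Kleinian
singularities, derived categories and Hall algebras}, Math. Ann.
{\bf 316} (2000), 565--576.

\bibitem[L1]{L1} I. Losev, {\em On Procesi bundles}, arXiv:1303.4617.

\bibitem[L2]{L2} I. Losev, {\em Derived equivalences for symplectic
reflection algebras}, arXiv:1704.05144.

\bibitem[MM]{MM} T. Matsusaka and D. Mumford, {\em Two fundamental
theorems on deformations of polarized varieties}, Amer. J. Math. {\bf 86}
(1964), 668--684.

\bibitem[R]{R} M. Reid, {\em McKay correspondence},
arXiv:alg-geom/9702016.

\end{thebibliography}
\end{document}
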